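\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Db}{D^b_{\!\mathrm{coh}}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\iso}{\simeq}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
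\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{theorem}

\title{Holomorphic two-forms and semi-orthogonal decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Db(X) = \langle \cA, \cB \rangle$ be a semi-orthogonal decomposition for a smooth complex projective variety $X$, and assume that both components contain objects of nonzero rank. We show that $X$ has an almost holomorphic fibration whose general fiber has dimension $d > 0$ and no nonconstant holomorphic forms of degree $1$, $2$, $d-1$ or $d$. In dimension at most four this gives a classification: a birational class contains a variety with such a decomposition if and only if it contains a fibration whose general fiber has positive dimension and exceptional structure sheaf. The main tool is a rigidity property attached to $H^2(X, \OO_X)$. By twisting with a very general analytic gerbe and then untwisting, we replace an arbitrary decomposition by one with the same topological invariants whose projection kernels have isotropic support with respect to all holomorphic two-forms.
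\end{abstract}
\maketitle

\section{Introduction}

The minimal model program suggests two kinds of semi-orthogonal decompositions. In those coming from birational contractions one component is supported on a subvariety of smaller dimension. In those coming from Mori fiber spaces both components are visible at the generic point. We say that a decomposition $\Db(X) = \langle \cA, \cB \rangle$ is \textit{of fiber type} if each of $\cA$ and $\cB$ contains an object of nonzero rank. Such decompositions also exist on varieties that are not uniruled. Call a smooth projective variety $F$ \textit{acyclic} if $H^i(F, \OO_F) = 0$ for all $i > 0$; Fano varieties and Enriques surfaces are examples. Every surjective morphism of smooth projective varieties with a positive-dimensional acyclic general fiber produces a decomposition of fiber type. It is natural to ask whether acyclic fibrations account for all varieties with such a decomposition.

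The known obstructions to decomposability come from holomorphic forms of the top degree and of degree one. Kawatani and Okawa~\cite{KO} proved that one of the two components is supported in the base locus of $|K_X|$, and that both are preserved by $\Pic^0(X)$. The second statement was developed further in~\cite{Lin, Cau, Pir23, Oka}, and Pirozhkov~\cite{Pir25, Pir26} extended it to line bundles on thickenings of the support. For surfaces there are no other degrees, and the question has a positive answer. Starting from dimension three these methods say nothing about a variety with $p_g = q = 0$.

In this paper we obtain obstructions from forms of degree two. Our main result is the following:

\begin{theorem}[{see Theorem~\ref{thm:main}}]
\label{thm:main_intro}
Let $X$ be a smooth complex projective variety with a semi-orthogonal decomposition of fiber type. Then there exist a dense open subset $X^0 \subset X$ and a smooth projective morphism $X^0 \to Y^0$ with connected fibers $F$ of dimension $d > 0$ such that
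\[ H^0(F, \Omega^i_F) = 0 \quad \text{for every positive } i \in \{1,\, 2,\, d-1,\, d\}. \]
\end{theorem}

For $d \leq 4$ this means that $F$ is acyclic, so the question is settled up to dimension four.

\begin{corollary}[{see Corollary~\ref{cor:classification}}]
Let $X$ be a smooth complex projective variety of dimension at most four. Some smooth projective birational model of $X$ has a decomposition of fiber type if and only if some smooth projective birational model of $X$ has a surjective morphism whose general fiber is acyclic of positive dimension.
\end{corollary}

The theorem follows from a statement about arbitrary decompositions. Let $P$ and $Q$ in $\Db(X \times X)$ be the Fourier--Mukai kernels of the projections to $\cB$ and $\cA$, and let $p_1, p_2\colon X \times X \to X$ be the two projections. We call the decomposition \textit{isotropic} if $p_1^*\eta - p_2^*\eta$ vanishes on $\supp(P) \cup \supp(Q)$ for every holomorphic form $\eta$ on $X$ of degree one or two. For one-forms this condition always holds, by the $\Pic^0$-invariance. For two-forms we show that it can be achieved after changing the decomposition. Recall that a \textit{phantom} is a nonzero admissible subcategory whose Grothendieck group and Hochschild homology vanish.

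\begin{theorem}[{see Theorem~\ref{thm:replacement}}]
\label{thm:replacement_intro}
For any semi-orthogonal decomposition $\Db(X) = \langle \cA, \cB \rangle$ of a smooth complex projective variety there exists an isotropic decomposition $\Db(X) = \langle \cA', \cB' \rangle$ whose projection kernels have the same classes in the topological $K$-theory of $X \times X$. It can be chosen so that a nonzero component is replaced by zero only if it is a phantom with nonzero Hochschild cohomology in degree $-1$.
\end{theorem}

A class in $H^1(X, \OO_X)$ gives a family of autoequivalences of $\Db(X)$, whereas a class in $H^2(X, \OO_X)$ only gives a deformation of this category, to twisted sheaves on a gerbe. The proof of Theorem~\ref{thm:replacement_intro} rests on three observations. First, the decomposition follows this deformation. Second, a very general analytic gerbe is so far from being torsion that all twisted complexes on it have isotropic support. Third, the gerbe is trivial near an isotropic subvariety, so the deformed kernels can be untwisted. The untwisting involves a choice, and Pirozhkov's invariance under line bundles defined near the support shows that the choice does not affect semi-orthogonality.

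The deformation of a decomposition through the triangle $P \to \OO_\Delta \to Q$ is an idea from~\cite{BOR}, where it is used for families of varieties. Deformations of Fourier--Mukai kernels in the direction of $H^2(X, \OO_X)$ were studied by Toda~\cite{Tod}, and generic twists and generic non-algebraic deformations were used to remove objects from the derived category of a K3 surface in~\cite{HMS}.

Theorem~\ref{thm:replacement_intro} also constrains decompositions that are not of fiber type. Call a subvariety of $X$ \textit{isotropic} if all holomorphic one-forms and two-forms on $X$ vanish on it. By~\cite{Pir25} the derived category is indecomposable if $K_X$ is nef and $\Bs|K_X|$ contains no surfaces. Up to phantoms, only isotropic surfaces matter:

\begin{theorem}[{see Theorem~\ref{thm:nef}}]
\label{thm:nef_intro}
Let $X$ be a smooth complex projective variety with nef canonical class. Assume either that $\Bs|K_X|$ contains no isotropic surface, or that $X$ is a product of curves and of surfaces with $p_g + q > 0$. Then in any nontrivial decomposition $\Db(X) = \langle \cA, \cB \rangle$ one component is a phantom with $\HH^{-1} \neq 0$.
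\end{theorem}

We do not exclude these phantoms. We also do not know whether the fiber in Theorem~\ref{thm:main_intro} can be chosen acyclic in all dimensions; the first undecided case is a fivefold whose only nonconstant holomorphic forms have degree three.

\textbf{Outline}. In Section~\ref{sec:twisted} we study twisted complexes and their supports. Section~\ref{sec:points} concerns projections of skyscraper sheaves. Theorem~\ref{thm:replacement_intro} is proved in Section~\ref{sec:replacement}, Theorem~\ref{thm:nef_intro} in Section~\ref{sec:nef}, and Theorem~\ref{thm:main_intro} in Section~\ref{sec:main}.

\textbf{Conventions}. Varieties are irreducible and, unless stated otherwise, defined over $\CC$. Functors between derived categories are derived. The words ``neighborhood'' and ``near'' refer to the analytic topology. In a decomposition $\langle \cA, \cB \rangle$ we have $\RHom(\cB, \cA) = 0$. A holomorphic form \textit{vanishes on} a Zariski closed subset $W$ if its pullback along every morphism from a smooth variety to $W$ is zero. By resolution of singularities and generic smoothness it is enough to check this on the smooth loci of the irreducible components of $W$.

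\section{Twisted complexes}
\label{sec:twisted}

We use Block's description of twisted sheaves by differential forms. Let $M$ be a complex manifold and let $\Lambda^\bullet$ be the sheaf of smooth $(0, \bullet)$-forms on $M$. Commutators and $\Lambda^\bullet$-linearity are understood in the graded sense.

\begin{definition}
Let $\beta$ be a $\dbar$-closed $(0,2)$-form on $M$. A \textit{$\beta$-twisted complex} $E$ is a graded smooth complex vector bundle $E^\bullet$ of finite total rank, together with an operator $D$ of total degree one on $\Lambda^\bullet \otimes E^\bullet$ which satisfies the Leibniz rule with respect to $\dbar$ and the equation $D^2 = \beta$. If $\beta = 0$, we call $E$ \textit{untwisted}. The part $D_0$ of $D$ that preserves the degree of forms makes $E^\bullet$ a complex of smooth vector bundles. The \textit{support} of $E$ is the set of points at which this complex is not exact.
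\end{definition}

Twisted complexes can be pulled back along holomorphic maps. If $E$ and $F$ are both $\beta$-twisted, then $\cHom(E, F)$ is untwisted; we denote its complex of global sections by $\Hom^\bullet(E, F)$. In this way $\beta$-twisted complexes form a dg category with a triangulated homotopy category.

\begin{theorem}[{Block~\cite[Sec.~4]{Blo}; see also \cite[Ch.~5, 6]{BSW}}]
\label{thm:block}
Any untwisted complex is locally isomorphic to the Dolbeault complex of a bounded complex of holomorphic vector bundles. If $M$ is compact, then sending $E$ to the complex of sheaves $(\Lambda^\bullet \otimes E^\bullet, D)$ gives an equivalence between the homotopy category of untwisted complexes and $\Db(M)$, compatible with pullbacks and tensor products.
\end{theorem}

For projective $M$ we identify the analytic and the algebraic derived categories by GAGA. Locally any $\beta$ has the form $\dbar\gamma$, and then $D - \gamma$ is an untwisted operator with the same $D_0$. Hence the support of a twisted complex is a closed analytic subset. We will use two more standard facts.

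\textit{Locality}. The complex $\cHom(E, F)$ consists of fine sheaves and is exact outside $\supp(E) \cap \supp(F)$. Therefore the cohomology of $\Hom^\bullet(E, F)$ can be computed on any neighborhood of this intersection. In particular, restriction to an open set $U$ is fully faithful on the homotopy category of complexes supported in $U$.

\textit{Semicontinuity}. Let $M$ be compact and let $E$ be untwisted. After a choice of Hermitian metrics the Laplacian $[D, D^*]$ is elliptic. Hence, if $D$ depends continuously on a parameter in the $C^\infty$ topology, the vanishing of a given cohomology group of the complex of global sections is an open condition. Where it holds, the inverse of the Laplacian in that degree depends continuously on the parameter.

We begin by showing that the twist matters only near the support.

\begin{lemma}
\label{lem:retwist}
Let $E$ be a $\beta$-twisted complex and let $\beta'$ be another $\dbar$-closed $(0,2)$-form. Let $\gamma$ be a smooth $(0,1)$-form on $M$ such that $\beta' - \beta = \dbar\gamma$ on a neighborhood $U$ of $\supp(E)$. Then there is a $\beta'$-twisted complex $E^\gamma$ with the same $(E^\bullet, D_0)$ whose operator equals $D + \gamma$ on $U$. This operator can be chosen to depend affine-linearly on $(\beta', \gamma)$.
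\end{lemma}

\begin{proof}
On $M \setminus \supp(E)$ choose a smooth contraction $h_0$ of the exact complex $(E^\bullet, D_0)$ with $h_0^2 = 0$, and extend it $\Lambda^\bullet$-linearly. The operator $u = [D, h_0]$ is $\Lambda^\bullet$-linear, and $u - 1$ raises the degree of forms, so $u$ is invertible. It commutes with $D$ since $D^2$ is central, and with $h_0$ since $h_0^2 = 0$. Thus $h = h_0 u^{-1}$ satisfies
\begin{equation}
\label{eq:contraction}
[D, h] = 1, \qquad h^2 = 0.
\end{equation}
The $\dbar$-closed form $\epsilon = \beta' - \beta - \dbar\gamma$ is zero on $U$, so $\epsilon h$ extends by zero to $M$. We have
\[ (D + \gamma + \epsilon h)^2 = \beta + \dbar\gamma + \epsilon [D, h] + \epsilon^2 h^2 = \beta', \]
and we define $E^\gamma$ by this operator.
\end{proof}

By locality, $E^\gamma$ is well defined up to homotopy equivalence. The forms $\gamma$ will be provided by the next lemma.

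\begin{lemma}
\label{lem:exact_near}
Let $M$ be a smooth projective variety and let $\sigma$ be a holomorphic two-form which vanishes on a Zariski closed subset $W \subset M$. Then there is a smooth $(0,1)$-form $\gamma$ on $M$ such that $\bar\sigma = \dbar\gamma$ near $W$.
\end{lemma}

\begin{proof}
Let $\widetilde{W}$ be the disjoint union of resolutions of the components of $W$. By~\cite[Prop.~8.2.7]{Del} the restriction maps from $H^2(M, \CC)$ to $H^2(W, \CC)$ and to $H^2(\widetilde{W}, \CC)$ have the same kernel. So the class of the closed form $\bar\sigma$ is zero in $H^2(W, \CC)$, and $\bar\sigma$ is $d$-exact on a neighborhood that deformation retracts to $W$. Take the $(0,1)$-part of a primitive and multiply it by a cutoff function.
\end{proof}

Next we show that a semi-orthogonal triangle follows any deformation of its middle term. The proof is the usual argument of Kuranishi.

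\begin{lemma}
\label{lem:kuranishi}
Let $M$ be compact, and let $P$ and $Q$ be untwisted complexes such that $\Hom^\bullet(P, Q)$ is acyclic. Let $E = P \oplus Q$ be an untwisted complex with the operator
\[ D = \begin{pmatrix} D_P & \delta \\ 0 & D_Q \end{pmatrix}. \]
Suppose that $E_\alpha = (E^\bullet, D + N_\alpha)$ is a $\beta_\alpha$-twisted complex, where the $\Lambda^\bullet$-linear operator $N_\alpha$ depends linearly on a vector $\alpha$ in a finite-dimensional complex vector space. Then for small $\alpha$ there are exact sequences of $\beta_\alpha$-twisted complexes
\[ 0 \to P_\alpha \to E_\alpha \to Q_\alpha \to 0, \]
where $P_\alpha$ and $Q_\alpha$ have underlying bundles $P^\bullet$ and $Q^\bullet$, depend holomorphically on $\alpha$, and are equal to $P$ and $Q$ for $\alpha = 0$.
\end{lemma}

\begin{proof}
Write $D + N_\alpha = \left(\begin{smallmatrix} a & b \\ c & e \end{smallmatrix}\right)$. For $\phi \in \Hom^0(P, Q)$ we have
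\begin{equation}
\label{eq:conjugate}
\begin{pmatrix} 1 & 0 \\ -\phi & 1 \end{pmatrix}
\begin{pmatrix} a & b \\ c & e \end{pmatrix}
\begin{pmatrix} 1 & 0 \\ \phi & 1 \end{pmatrix}
= \begin{pmatrix} a + b\phi & b \\ R & e - \phi b \end{pmatrix},
\end{equation}
where $R = c + e\phi - \phi a - \phi b \phi$. It is enough to find $\phi = \phi_\alpha$, holomorphic in $\alpha$, with $\phi_0 = 0$ and $R = 0$; the diagonal entries then define $P_\alpha$ and $Q_\alpha$.

Let $\dd$ be the differential of $\Hom^\bullet(P, Q)$. Then $R = \dd\phi + T(\alpha, \phi)$, where $T$ is a polynomial expression without derivatives and $T(0, \phi) = -\phi\delta\phi$. Since the complex is acyclic, Hodge theory gives an operator $G$ of degree $-1$ such that $\dd G + G \dd = 1$ and $G^2 = 0$, which is bounded from the Sobolev space $H^s$ to $H^{s+1}$ for every $s$. Fix $s > \dim_\CC M$, so that multiplication is bounded on $H^s$. By the implicit function theorem the equation
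\[ \phi + G\,T(\alpha, \phi) = 0 \]
has a solution $\phi_\alpha \in H^s$ with $\phi_0 = 0$ which is holomorphic in $\alpha$ on a ball. The equation itself shows, by induction, that on the same ball $\phi_\alpha$ is holomorphic with values in every $H^{s+k}$. In particular, it is smooth.

We have $G\phi = 0$, hence $G\dd\phi = \phi$, hence $GR = 0$ and $R = G\dd R$. The square of the matrix~\eqref{eq:conjugate} is the scalar $\beta_\alpha$, so its lower left entry is zero:
\[ R(a + b\phi) + (e - \phi b)R = 0. \]
Since $\dd R = R D_P + D_Q R$, we get $\|\dd R\|_s \leq C |\alpha| \, \|R\|_s$ for a constant $C$. Together with $R = G\dd R$ this forces $R = 0$ for small $\alpha$.
\end{proof}

The last result of this section is the source of isotropy. It says that a very general twist has very few twisted complexes.

\begin{proposition}
\label{prop:generic_twist}
Let $M$ be a smooth projective variety and let $V \subset H^0(M, \Omega^2_M)$ be a linear subspace. There is a countable union $\Sigma \subset V$ of proper affine subspaces with the following property: if $\sigma \in V \setminus \Sigma$, then all forms in $V$ vanish on the support of any $\bar\sigma$-twisted complex.
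\end{proposition}

\begin{proof}
Let $\kappa$ be a K\"ahler form with an integral cohomology class. For a subvariety $Z \subset M$ of dimension $d \geq 2$ consider the Hermitian form
\[ q_Z(\tau, \sigma) = \int_Z \tau \wedge \bar\sigma \wedge \kappa^{d-2} \]
on $V$. It depends only on the integral homology class of $Z$. For $\sigma = \tau$ the integrand is pointwise nonnegative, and $q_Z(\tau, \tau) = 0$ if and only if $\tau$ vanishes on $Z$.

Let $E$ be a $\bar\sigma$-twisted complex, let $Z$ be an irreducible component of $\supp(E)$ of dimension $d \geq 2$, and let $\nu\colon \widetilde{Z} \to Z \subset M$ be a projective resolution. On a Stein cover $\{U_i\}$ of $\widetilde{Z}$ write
\begin{equation}
\label{eq:cech}
\nu^*\bar\sigma = \dbar\gamma_i, \qquad \gamma_i - \gamma_j = \dbar f_{ij}, \qquad a_{ijk} = f_{ij} + f_{jk} + f_{ki},
\end{equation}
with $f_{ji} = -f_{ij}$. The functions $a_{ijk}$ are holomorphic, and up to sign they represent the class of $\nu^*\bar\sigma$ in $H^2(\widetilde{Z}, \OO)$. Subtracting $\gamma_i$ from the operator of $\nu^*E$ we get an untwisted complex $E_i$ on $U_i$. Multiplication by $\exp(f_{ij})$ is an isomorphism $E_j \to E_i$, and on a triple intersection these isomorphisms compose to $\exp(a_{ijk})$.

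Since $\nu^*E$ has full support, for some $m$ the coherent sheaves $\cH^m(E_i)$ have rank $r > 0$. Their determinants are line bundles that glue up to $\exp(r a_{ijk})$, so this cocycle is trivial in $H^2(\widetilde{Z}, \OO^*)$. By the exponential sequence $r\nu^*\bar\sigma$ is the $(0,2)$-component of $2\pi\sqrt{-1}\,c$ for some $c \in H^2(\widetilde{Z}, \ZZ)$. Let $z \in H_2(M, \ZZ)$ be the pushforward of the Poincar\'e dual of $c \cup \nu^*[\kappa]^{d-2}$. Then
\begin{equation}
\label{eq:periods}
r\, q_Z(\tau, \sigma) = 2\pi\sqrt{-1} \int_z \tau \qquad \text{for all } \tau \in V.
\end{equation}
There are only countably many triples $(r, q_Z, z)$. For each triple with $q_Z \neq 0$ the set of solutions $\sigma$ of~\eqref{eq:periods} is empty or a proper affine subspace of $V$. Let $\Sigma$ be the union of these sets. If $\sigma \notin \Sigma$, then $q_Z = 0$ for every component $Z$ as above, which is the claim.
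\end{proof}

\section{Projections of skyscraper sheaves}
\label{sec:points}

Let $X$ be a smooth projective variety. The results of this section are analytic versions of arguments of Kawatani--Okawa~\cite{KO} and Pirozhkov~\cite{Pir25, Pir26}, with neighborhoods in place of infinitesimal thickenings. We include the proofs because we need them for triangles that are not yet known to come from a decomposition.

\begin{definition}
A \textit{point triangle} at $x \in X$ is a distinguished triangle
\[ B \to \OO_x \to A \xrightarrow{\delta} B[1] \]
in $\Db(X)$ with $\RHom(B, A) = 0$. Its \textit{support} is the closed set $Z = \supp(A) \cup \supp(B)$.
\end{definition}

Note that $x \in Z$ and that $\delta$ is an isomorphism away from $x$.

Let $\theta$ be a smooth $(0,1)$-form on $X$ which is $\dbar$-closed near $Z$. Near $Z$ the operator $\dbar + \theta$ defines a holomorphic line bundle $L_\theta$. Any topologically trivial line bundle on a neighborhood of $Z$ has this form on a smaller neighborhood. For a complex $E$ supported on $Z$, the untwisted complex $E^\theta$ of Lemma~\ref{lem:retwist} is equal to $E \otimes L_\theta$ near $Z$. By locality, $E \mapsto E^\theta$ is an exact autoequivalence of the subcategory of objects of $\Db(X)$ supported on $Z$. Moreover, $(E^\theta)^{\theta'} \iso E^{\theta + \theta'}$ and $\OO_x^\theta \iso \OO_x$.

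\begin{lemma}
\label{lem:invariance}
The support $Z$ of a point triangle is connected. For any $\theta$ as above we have $A^\theta \iso A$ and $B^\theta \iso B$.
\end{lemma}

\begin{proof}
A connected component of $Z$ not containing $x$ would give a common nonzero direct summand of $A$ and $B[1]$, which is impossible.

By semicontinuity, $\RHom(B^{t\theta}, A)$ and $\RHom(B, A^{t\theta})$ vanish for small $t \in \CC$. So the identity of $\OO_x$ extends, in both directions, to a morphism between the given triangle and the point triangle $B^{t\theta} \to \OO_x \to A^{t\theta}$. The only endomorphism of a point triangle that extends the identity of $\OO_x$ is the identity, so these morphisms are mutually inverse. Now take $t = 1/N$ for a large integer $N$ and iterate.
\end{proof}

\begin{corollary}
\label{cor:albanese}
The support $Z$ of a point triangle lies in a fiber of the Albanese morphism of $X$. If $\dim Z = 1$, then all irreducible components of $Z$ are rational curves.
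\end{corollary}

\begin{proof}
Let $g\colon C \to Z \subset X$ be the normalization of an irreducible curve in $Z$. The complex $g^*A$ has a cohomology sheaf $\cF$ of rank $r > 0$. By Lemma~\ref{lem:invariance} we have $\cF \otimes g^*L_{t\theta} \iso \cF$ for all $t \in \CC$. Taking determinants, we see that $g^*L_{rt\theta}$ is trivial for all $t$. Hence $g^*\theta = 0$ in $H^1(C, \OO_C)$.

Applying this to the conjugates of holomorphic one-forms on $X$, we conclude that the Albanese morphism contracts all curves in the connected set $Z$. If $\dim Z = 1$, choose a neighborhood $U$ that deformation retracts to $Z$. The composition
\[ H^1(U, \CC) = H^1(Z, \CC) \to H^1(C, \CC) \to H^1(C, \OO_C) \]
is surjective. It is also zero, since we may take for $\theta$ the $(0,1)$-part of a closed one-form on $U$ times a cutoff function. Thus $C$ has genus zero.
\end{proof}

\begin{corollary}
\label{cor:sections}
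Let $Z \neq \{x\}$ be the support of a point triangle at $x$, and let $L$ be a topologically trivial holomorphic line bundle on a neighborhood $U$ of $Z$. Then every section $s \in H^0(U, \omega_X \otimes L)$ is zero at every point of $Z$.
\end{corollary}

\begin{proof}
We may assume that $L = L_\theta$. By locality, $\delta \otimes s$ defines a morphism from $A$ to $B^\theta \otimes \omega_X[1] \iso B \otimes \omega_X[1]$. By Serre duality and the vanishing of $\RHom(B, A)$ this morphism is zero. On the open subset of $U \setminus \{x\}$ where $s \neq 0$ it is also an isomorphism, so $A$ and $B$ vanish there. Thus $s$ is zero on $Z \setminus \{x\}$, which is dense in $Z$ by Lemma~\ref{lem:invariance}.
\end{proof}

\section{Isotropic decompositions}
\label{sec:replacement}

For an object $K \in \Db(X \times X)$ we write $\Phi_K(-) = p_{2*}(p_1^*(-) \otimes K)$ and $K_x = \Phi_K(\OO_x) = K|_{\{x\} \times X}$. By~\cite[Thm.~7.1]{Kuz11} and its proof, for any decomposition $\Db(X) = \langle \cA, \cB \rangle$ there is a distinguished triangle
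\begin{equation}
\label{eq:kernels}
P \to \OO_\Delta \to Q \xrightarrow{\delta} P[1]
\end{equation}
on $X \times X$ such that $\Phi_P(E) \to E \to \Phi_Q(E)$ is the projection triangle of $E$, with $\Phi_P(E) \in \cB$ and $\Phi_Q(E) \in \cA$. The Hochschild cohomology of the components is given by $\HH^\bullet(\cA) = \Ext^\bullet(Q, Q)$ and $\HH^\bullet(\cB) = \Ext^\bullet(P, P)$, see~\cite{Kuz09}.

We call $W = \supp(P) \cup \supp(Q)$ the \textit{correspondence} of the decomposition. It contains the diagonal. Its fiber $W_x = \{ y \mid (x, y) \in W \}$ is the support of the point triangle $P_x \to \OO_x \to Q_x$, and in particular it is connected. If the decomposition is isotropic, then all components of $W_x$ are isotropic subvarieties of $X$.

Triangles coming from decompositions are easy to recognize:

\begin{lemma}
\label{lem:criterion}
For a distinguished triangle of the form~\eqref{eq:kernels} the following are equivalent:
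\begin{enumerate}
\item $\RHom(P_x, Q_y) = 0$ for all $x, y \in X$;
\item the triangle comes from a semi-orthogonal decomposition as above;
\item $\Phi_P \circ \Phi_Q = 0$ and $\Phi_Q \circ \Phi_P = 0$.
\end{enumerate}
If these conditions hold, then $p_{1*}\cHom(P, Q) = 0$ and $p_{2*}\cHom(P, Q) = 0$.
\end{lemma}

\begin{proof}
The functors $\Phi_P$ and $\Phi_Q$ have both adjoints, and skyscraper sheaves form a spanning class. So (1) implies that $\RHom(\Phi_P(E), \Phi_Q(F)) = 0$ for all $E$ and $F$, and the thick subcategories generated by the images of $\Phi_Q$ and $\Phi_P$ form the decomposition required in (2). Clearly (2) implies (3). If (3) holds, then the morphism $\Phi_P\Phi_P(E) \to \Phi_P(E)$ is invertible, and its composition with any morphism $\Phi_P(E) \to \Phi_Q(F)$ factors through $\Phi_P\Phi_Q(F) = 0$. This gives (1).

The derived fiber of $p_{1*}\cHom(P, Q)$ at $x$ is $\RHom(P_x, Q_x) = 0$. Condition (3) says that both convolutions of $P$ and $Q$ vanish, so it is preserved by exchanging the factors of $X \times X$. This gives the statement for $p_2$.
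\end{proof}

\begin{theorem}
\label{thm:replacement}
Let $X$ be a smooth projective variety with a decomposition $\Db(X) = \langle \cA, \cB \rangle$ and projection kernels $P$, $Q$. There exists a decomposition $\Db(X) = \langle \cA', \cB' \rangle$ with projection kernels $P'$, $Q'$ such that:
\begin{enumerate}
\item the decomposition $\langle \cA', \cB' \rangle$ is isotropic;
\item $[P'] = [P]$ and $[Q'] = [Q]$ in $K^0_{\mathrm{top}}(X \times X)$;
\item if $\cA' = 0$ and $\cA \neq 0$, then $[Q] = 0$ in the algebraic Grothendieck group $K_0(X \times X)$, so that $\cA$ is a phantom, and $\HH^{-1}(\cA) \neq 0$; the same holds for $\cB$ and $P$.
\end{enumerate}
If $\langle \cA, \cB \rangle$ is of fiber type, then so is $\langle \cA', \cB' \rangle$.
\end{theorem}

\begin{proof}
\textit{Step 1: twisting}. Represent $P$ and $Q$ by untwisted complexes on $X \times X$, and $\delta$ by a closed morphism. The resulting extension $E = P \oplus Q$ represents $\OO_\Delta$, so its support is $\Delta$. The complex $\Hom^\bullet(P, Q)$ is acyclic by Lemma~\ref{lem:criterion}.

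Let $\alpha$ run over the space of antiholomorphic two-forms on $X$ and put $\beta_\alpha = p_2^*\alpha - p_1^*\alpha$. This form vanishes on the diagonal. Applying Lemma~\ref{lem:exact_near} to a basis, we find $(0,1)$-forms $\mu_\alpha$, linear in $\alpha$, such that $\beta_\alpha = \dbar\mu_\alpha$ near $\Delta$. Lemma~\ref{lem:retwist} gives $\beta_\alpha$-twisted complexes $E_\alpha = E^{\mu_\alpha}$. By Lemma~\ref{lem:kuranishi}, for $\alpha$ in a small ball around zero we have exact sequences
\begin{equation}
\label{eq:twisted_sequence}
0 \to P_\alpha \to E_\alpha \to Q_\alpha \to 0.
\end{equation}

The restrictions $P_{\alpha, x}$ and $Q_{\alpha, y}$ to $\{x\} \times X$ and $\{y\} \times X$ are both $\alpha$-twisted complexes on $X$. Thus we have a continuous family of untwisted complexes $\cHom(P_{\alpha, x}, Q_{\alpha, y})$ parametrized by $(\alpha, x, y)$. By semicontinuity and the compactness of $X \times X$ we can shrink the ball so that
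\begin{equation}
\label{eq:twisted_orthogonality}
\Hom^\bullet(P_{\alpha, x}, Q_{\alpha, y}) \text{ is acyclic for all } x, y \in X.
\end{equation}

\textit{Step 2: the choice of $\alpha$}. Suppose that $Q \neq 0$ and $\Ext^{-1}(Q, Q) = 0$. We claim that $\supp(Q_\alpha) \neq \varnothing$ for all small $\alpha$. Let $\dd_\alpha$ be the differential of $\Hom^\bullet(Q_\alpha, Q_\alpha)$. For small $\alpha$ its Laplacian $\Box_\alpha$ is invertible in degree $-1$, and the element $v_\alpha = \Box_\alpha^{-1}\dd_\alpha^*(\mathrm{id})$ depends continuously on $\alpha$. If $\supp(Q_\alpha)$ is empty, then the identity is exact by~\eqref{eq:contraction}, and therefore $\dd_\alpha v_\alpha = \mathrm{id}$. If this happened for a sequence of $\alpha$ tending to zero, the identity of $Q$ would be exact, a contradiction. We shrink the ball so that the claim, and the analogous claim for $P$, holds on all of it.

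Now apply Proposition~\ref{prop:generic_twist} to the space of forms $p_2^*\sigma - p_1^*\sigma$ on $X \times X$, where $\sigma \in H^0(X, \Omega^2_X)$. It shows that we can fix $\alpha$ in our ball so that all these forms vanish on the Zariski closed set
\[ W' = \supp(P_\alpha) \cup \supp(Q_\alpha) \supset \Delta. \]

\textit{Step 3: untwisting}. By Lemma~\ref{lem:exact_near} there is a $(0,1)$-form $\gamma$ with $\beta_\alpha = \dbar\gamma$ near $W'$. The restriction of $\mu_\alpha - \gamma$ to $\Delta \iso X$ is $\dbar$-closed. After adding its pullback along $p_1$ to $\gamma$, we may assume that this restriction is zero. Define untwisted complexes
\[ P' = (P_\alpha)^{-\gamma}, \qquad E' = (E_\alpha)^{-\gamma}, \qquad Q' = (Q_\alpha)^{-\gamma}. \]
The complex $E'$ is supported on $\Delta$, and near $\Delta$ it is equal to $E \otimes L_{\mu_\alpha - \gamma}$. This line bundle is trivial on $\Delta$, so $E' \iso \OO_\Delta$. Near $W'$ the maps in~\eqref{eq:twisted_sequence} commute with the new operators. By locality we obtain a distinguished triangle
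\[ P' \to \OO_\Delta \to Q' \to P'[1] \]
in $\Db(X \times X)$ with $\supp(P') \cup \supp(Q') = W'$.

\textit{Step 4: semi-orthogonality}. We check condition (1) of Lemma~\ref{lem:criterion}. Let $\gamma_x$ be the restriction of $\gamma$ to $\{x\} \times X$. Near $W'_x$ the operators of $P'_x$ and $Q'_x$ are obtained from those of $P_{\alpha, x}$ and $Q_{\alpha, x}$ by subtracting the same form $\gamma_x$, which does not change the complex $\cHom$. So $\RHom(P'_x, Q'_x) = 0$ by~\eqref{eq:twisted_orthogonality} and locality. In other words, $P'_x \to \OO_x \to Q'_x$ is a point triangle with support $W'_x$.

For $x \neq y$ the forms $\gamma_x$ and $\gamma_y$ need not agree near $W'_x \cap W'_y$. However, all holomorphic two-forms on $X$ vanish on $W'_x \cup W'_y$. By Lemma~\ref{lem:exact_near} there is a single form $\lambda$ with $\alpha = \dbar\lambda$ near this union. The form $\gamma_x - \lambda$ is $\dbar$-closed near $W'_x$, so Lemma~\ref{lem:invariance} gives
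\[ P'_x \iso (P'_x)^{\gamma_x - \lambda} \iso (P_{\alpha, x})^{-\lambda}. \]
In the same way $Q'_y \iso (Q_{\alpha, y})^{-\lambda}$. Now both complexes are untwisted by the same form, and $\RHom(P'_x, Q'_y) = 0$ by~\eqref{eq:twisted_orthogonality} and locality. Thus $P'$ and $Q'$ are the projection kernels of a decomposition $\langle \cA', \cB' \rangle$ with correspondence $W'$.

\textit{Step 5: properties (1) and (2)}. The isotropy condition for two-forms holds by Step 2. By Corollary~\ref{cor:albanese} the set $W'$ lies in the fiber square of the Albanese morphism, which gives the condition for one-forms.

A homotopy equivalence of untwisted complexes induces a homotopy equivalence of the underlying complexes of smooth bundles. Hence the topological class of an object is the alternating sum of the bundles in any untwisted complex representing it. We have never changed the bundles, so (2) holds. By the Grothendieck--Riemann--Roch theorem it follows that for $A \in \cA$ the object $\Phi_{Q'}(A) \in \cA'$ has the same rank as $A$, and similarly for $\cB$. This proves the last claim of the theorem.

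\textit{Step 6: property (3)}. Suppose that $\cA \neq 0$ and $\cA' = 0$, so that $\supp(Q_\alpha) = \varnothing$. Then $\HH^{-1}(\cA) \neq 0$ by Step 2. Let $\mathbb{D} \subset \CC$ be a disc around zero, with coordinate $t$ and radius slightly larger than one. Since $Q_{t\alpha}$ depends holomorphically on $t$, these complexes form a single $t\beta_\alpha$-twisted complex $\mathbf{Q}$ on $X \times X \times \mathbb{D}$. The image of its support in $\mathbb{D}$ is an analytic subset not containing $1$, so it is discrete. After shrinking $\mathbb{D}$ the support lies in the fiber over zero.

Choose $\gamma_i$, $f_{ij}$, $a_{ijk}$ for the form $\beta_\alpha$ on $X \times X$ as in~\eqref{eq:cech}, and untwist $\mathbf{Q}$ locally by the forms $t\gamma_i$. The cohomology sheaves $\cH^m$ of $\mathbf{Q}$ are then objects of the abelian category of coherent sheaves glued up to the cocycle $\exp(t a_{ijk})$. Each $\cH^m$ is annihilated by a power of $t$. The objects annihilated by $t$ are ordinary coherent sheaves on $X \times X$. The function
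\[ \cH \mapsto [\operatorname{coker}(t\colon \cH \to \cH)] - [\ker(t\colon \cH \to \cH)] \in K_0(X \times X) \]
is additive in short exact sequences and is zero on objects annihilated by $t$. So it is zero on each $\cH^m$. On the other hand, $Q$ is the restriction of $\mathbf{Q}$ to $t = 0$, so $[Q]$ is the alternating sum of the values of this function on the sheaves $\cH^m$. Hence $[Q] = 0$. The groups $K_0(\cA)$ and $\HH_\bullet(\cA)$ are the images of the operators induced by $[Q]$ on $K_0(X)$ and $\HH_\bullet(X)$, so they vanish. The argument for $\cB$ is the same.
\end{proof}

\section{Varieties with nef canonical class}
\label{sec:nef}

Once the projections of skyscraper sheaves are supported on curves, or on products of curves, the method of~\cite{Pir25} applies. If $p_g(X) = 0$, we put $\Bs|K_X| = X$.

\begin{theorem}
\label{thm:nef}
Let $X = X_1 \times \dots \times X_r$, $r \geq 1$, be a product of smooth projective varieties with nef canonical classes. Assume that for every isotropic subvariety of $X$ contained in $\Bs|K_X|$ its image in each $X_i$ has dimension at most one. Then in any decomposition $\Db(X) = \langle \cA, \cB \rangle$ with nonzero components one component is a phantom with $\HH^{-1} \neq 0$.
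\end{theorem}

The first case of Theorem~\ref{thm:nef_intro} is the case $r = 1$. The second case follows since an isotropic subvariety of $X$ cannot dominate a factor that has a nonzero holomorphic one-form or two-form.

\begin{proof}
By Theorem~\ref{thm:replacement} it is enough to show that an isotropic decomposition has a zero component. Let $W$ be its correspondence, and suppose that $W_x \neq \{x\}$ for some point $x = (x_1, \dots, x_r)$. By Corollary~\ref{cor:sections} we have $W_x \subset \Bs|K_X|$. So the image $C_i \subset X_i$ of $W_x$ is a point or a connected, possibly reducible, curve.

On each one-dimensional irreducible component $C$ of $C_i$ choose $K_{X_i} \cdot C \geq 0$ distinct smooth points of $C_i$ different from $x_i$. Through each of them choose a germ of a smooth hypersurface transversal to $C_i$. In a sufficiently small neighborhood $U_i$ of $C_i$ these germs form an effective divisor $H_i$ not containing $x_i$. We may assume that $U_i$ deformation retracts to $C_i$, so that a class in $H^2(U_i, \ZZ)$ is determined by its degrees on the components of $C_i$. Then the line bundle $L_i = \OO_{U_i}(H_i) \otimes \omega_{X_i}^{-1}$ is topologically trivial.

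On the neighborhood $U_1 \times \dots \times U_r$ of $W_x$ we get a topologically trivial line bundle $L = L_1 \boxtimes \dots \boxtimes L_r$ and a section of $\omega_X \otimes L$ which is nonzero at $x$. This contradicts Corollary~\ref{cor:sections}. Therefore $W = \Delta$.

Two nonzero complexes supported at the same point are never semi-orthogonal, so for each $x$ exactly one of $P_x$ and $Q_x$ is nonzero. Thus the connected set $\Delta$ is the disjoint union of $\supp(P)$ and $\supp(Q)$, and one of the kernels is zero.
\end{proof}

\section{Proof of the main theorem}
\label{sec:main}

By an \textit{almost holomorphic fibration} of a smooth projective variety $X$ we mean a smooth projective morphism $X^0 \to Y^0$ with geometrically connected fibers, where $X^0 \subset X$ is a dense Zariski open subset. We allow $Y^0$ to be a point, and we freely replace $Y^0$ by a dense open subset. We use the same notion over any field of characteristic zero. Our fibrations will come from the following quotient theorem.

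\begin{theorem}[{Campana~\cite{Cam}; see \cite[Thm.~IV.4.16]{Kol96}}]
\label{thm:quotient}
Let $X$ be a smooth projective variety and let $W \subset X \times X$ be a closed subset containing the diagonal such that all fibers $W_x$ are connected. Then there is an almost holomorphic fibration of $X$ each fiber of which is a class of the equivalence relation on $X$ generated by $W$.
\end{theorem}

First we check that a decomposition restricts to the fibers of such a quotient.

\begin{lemma}
\label{lem:restriction}
Let $\Db(X) = \langle \cA, \cB \rangle$ be a decomposition of fiber type with correspondence $W$. Let $f\colon X^0 \to Y^0$ be an almost holomorphic fibration whose fibers are unions of classes of the equivalence relation generated by $W$. Then the geometric generic fiber $F$ of $f$ has a decomposition of fiber type.
\end{lemma}

\begin{proof}
We may assume that $Y^0$ is smooth and affine. By assumption
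\[ W \cap (X^0 \times X) = W \cap (X \times X^0) \subset X^0 \times_{Y^0} X^0. \]
So the restriction of $P$ to $X^0 \times X^0$ defines an endofunctor $\Phi^0$ of $\Db(X^0)$ such that $\Phi^0(E|_{X^0}) \iso \Phi_P(E)|_{X^0}$ for all $E \in \Db(X)$.

Let $A \in \cA$, let $y \in Y^0$ be a closed point, and let $X_y$ be the fiber over $y$. The sheaf $\OO_y$ lies in the thick subcategory generated by $\OO_{Y^0}$. Hence $A \otimes \OO_{X_y}$ lies in the thick subcategory of $\Db(X^0)$ generated by $A|_{X^0}$, and so it is annihilated by $\Phi^0$. The object $\Phi_P(A \otimes \OO_{X_y})$ is supported on $X_y \subset X^0$, so it is zero. This means that $A \otimes \OO_{X_y} \in \cA$. Consequently, for $B \in \cB$ we have
\[ \RHom_{X_y}(B|_{X_y}, A|_{X_y}) = \RHom_X(B, A \otimes \OO_{X_y}) = 0. \]
Since this holds for all $y$, we get $f_*(\cHom(B, A)|_{X^0}) = 0$.

By flat base change the thick subcategories $\cA_F$ and $\cB_F$ of $\Db(F)$ generated by the pullbacks of $\cA$ and $\cB$ are semi-orthogonal. The extensions of objects of $\cA_F$ by objects of $\cB_F$ then form a thick subcategory. It contains all powers of an ample line bundle, so $\Db(F) = \langle \cA_F, \cB_F \rangle$. Pullback to $F$ preserves ranks.
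\end{proof}

The next proposition is where the isotropy is used. We keep track of a field of definition because we are going to apply it to a generic fiber.

\begin{proposition}
\label{prop:low_degree}
Let $K \subset \CC$ be a subfield whose algebraic closure is $\CC$, and let $X$ be a smooth projective geometrically connected variety over $K$. Assume that $X_\CC$ has a decomposition of fiber type and a nonzero holomorphic form $\eta$ of degree one or two. Then $X$ has an almost holomorphic fibration over $K$ with a positive-dimensional base whose geometric generic fiber has a decomposition of fiber type.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:replacement} the variety $X_\CC$ has an isotropic decomposition of fiber type. Its correspondence is defined over a finite extension of $K$. Let $W$ be the union of its finitely many Galois conjugates. Each fiber $W_x$ is a union of connected sets containing $x$, so it is connected. Since the Galois group preserves the space of regular forms of each degree, $p_1^*\eta - p_2^*\eta$ vanishes on $W$. Let $f$ be the almost holomorphic fibration of $X_\CC$ given by Theorem~\ref{thm:quotient}. By Lemma~\ref{lem:restriction} its geometric generic fiber has a decomposition of fiber type.

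Suppose that the base of $f$ is a point. Let $W^{(m)} \subset X_\CC^{m+1}$ be the closed set of sequences $(x_0, \dots, x_m)$ in which each pair of consecutive points lies in $W$ or in its transpose. The images of the maps $(x_0, x_m)\colon W^{(m)} \to X_\CC \times X_\CC$ cover the target. As $\CC$ is uncountable, an irreducible component of some $W^{(m)}$ maps surjectively. On a resolution of this component we have
\[ x_0^*\eta = x_1^*\eta = \dots = x_m^*\eta. \]
Hence $p_1^*\eta = p_2^*\eta$ on $X_\CC \times X_\CC$, which is absurd. So the base has positive dimension.

The function field of the base consists of the rational functions that are constant on general equivalence classes. Since $W$ is Galois invariant, so is this subfield of $\CC(X)$. By Galois descent $f$ comes from a rational map $X \dashrightarrow Y$ of projective varieties over $K$. Such a map is proper over a dense open subset of $Y$ exactly when the exceptional locus of the projection from its graph to $X$ does not dominate $Y$. This condition can be checked over $\CC$, and so can the smoothness and the connectedness of the general fiber.
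\end{proof}

The two highest degrees are handled by Serre duality. The first claim below is a special case of~\cite[Thm.~1.1]{KO}.

\begin{proposition}
\label{prop:high_degree}
Let $X$ be a smooth projective variety of dimension $n$ with a decomposition of fiber type. Then $H^0(X, \omega_X) = 0$. If $H^1(X, \omega_X) \neq 0$, then $X$ is uniruled.
\end{proposition}

\begin{proof}
Both components contain objects with full support. By semi-orthogonality neither of them contains a nonzero object supported at a point, so $W_x \neq \{x\}$ for all $x \in X$. The first claim now follows from Corollary~\ref{cor:sections}.

Suppose that there is a non-split extension
\begin{equation}
\label{eq:extension}
0 \to \omega_X \to \cE \to \OO_X \to 0
\end{equation}
with class $\xi \in H^1(X, \omega_X)$. By Lemma~\ref{lem:criterion} we have $\RHom(P, Q \otimes p_2^*\omega_X) = 0$. By Serre duality on $X \times X$ this gives $\RHom(Q, P \otimes p_1^*\omega_X) = 0$, so $\delta \otimes p_1^*\xi = 0$. Outside the diagonal $\delta$ is an isomorphism, so there $\mathrm{id}_Q \otimes p_1^*\xi = 0$, i.e., the morphism $Q \otimes p_1^*\cE \to Q$ has a section. Consequently, for every cohomology sheaf $\cH$ of $Q$ the morphism $\cH \otimes p_1^*\cE \to \cH$ has a section outside the diagonal.

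Assume that $W$ has an irreducible component $Z$ with $p_1(Z) = X$ and $\dim Z \geq n + 2$. Choose $\cH$ whose support contains $Z$. Let $Z^\nu$ be the normalization of $Z$ and let $\pi\colon Z^\nu \to X$ be the map induced by $p_1$. Let $\cF$ be the non-derived pullback of $\cH$ to $Z^\nu$ modulo torsion; it has rank $r > 0$. Remove from $Z^\nu$ the preimage of the diagonal and the locus where $\cF$ is not locally free. Both have codimension at least two. On the remaining open set the morphism $\cF \otimes \pi^*\cE \to \cF$ has a section, whose trace is a section of $\pi^*\cE$ mapping to the constant function $r$. By normality it extends to $Z^\nu$, giving a global section of $\cE \otimes \pi_*\OO_{Z^\nu}$, where $\pi_*$ is non-derived. Since $\pi$ is surjective and $X$ is normal, the trace map of the Stein factorization splits the inclusion $\OO_X \subset \pi_*\OO_{Z^\nu}$. So the extension~\eqref{eq:extension} splits, a contradiction.

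Thus for a general $x \in X$ the fiber $W_x$ is a connected curve through $x$. By Corollary~\ref{cor:albanese} its components are rational, so $X$ is uniruled.
\end{proof}

\begin{theorem}
\label{thm:main}
Let $X$ be a smooth projective variety with a decomposition of fiber type. Then $X$ has an almost holomorphic fibration with fibers $F$ of dimension $d > 0$ such that $H^0(F, \Omega^i_F) = 0$ for every positive $i \in \{1, 2, d-1, d\}$.
\end{theorem}

\begin{proof}
If $X$ is uniruled, take the maximal rationally connected fibration~\cite[Sec.~IV.5]{Kol96}. Its fibers have positive dimension and no holomorphic forms of positive degree~\cite[Cor.~IV.3.8]{Kol96}.

Assume that $X$ is not uniruled. Consider the almost holomorphic fibrations $X^0 \to Y^0$ whose geometric generic fiber $F$ has a decomposition of fiber type. The map to a point is one of them. Choose one with the smallest $d = \dim F$. The derived category of a point is indecomposable, so $d > 0$. The algebraic closure of $K = \CC(Y^0)$ is isomorphic to $\CC$ as an abstract field. We fix an isomorphism and regard $F$ as a complex variety defined over $K$.

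If $F$ had a nonzero holomorphic form of degree one or two, Proposition~\ref{prop:low_degree} would give an almost holomorphic fibration of the generic fiber, defined over $K$. Spreading it out over an open subset of $Y^0$, we would get an almost holomorphic fibration of $X$ of the kind considered above with fibers of dimension less than $d$. Hence $H^0(F, \Omega^1_F) = H^0(F, \Omega^2_F) = 0$.

Since $X$ is not uniruled, neither is $F$. By Proposition~\ref{prop:high_degree} we have $H^0(F, \omega_F) = H^1(F, \omega_F) = 0$. By Serre duality and Hodge symmetry the second vanishing is equivalent to $H^0(F, \Omega_F^{d-1}) = 0$. Finally, the closed fibers have the same Hodge numbers as $F$.
\end{proof}

\begin{corollary}
\label{cor:classification}
For a smooth projective variety $X$ consider the following conditions:
\begin{enumerate}
\item some smooth projective variety birational to $X$ has a decomposition of fiber type;
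\item there is a surjective morphism $f\colon X' \to Y$ of smooth projective varieties, with $X'$ birational to $X$, whose general fiber is acyclic of positive dimension.
\end{enumerate}
Then (2) implies (1), and if $\dim X \leq 4$, the two conditions are equivalent.
\end{corollary}

\begin{proof}
Assume (2). By a theorem of Koll\'ar~\cite[Thm.~7.1]{Kol86}, for a morphism of smooth projective varieties with acyclic general fiber the derived pushforward $f_*\OO_{X'}$ is isomorphic to $\OO_Y$. So $\Db(X') = \langle \ker f_*, f^*\Db(Y) \rangle$. The second component contains $\OO_{X'}$. For a line bundle $L$ the cone of $f^*f_*L \to L$ lies in the first component. Its rank is $1 - \chi(F, L|_F)$, where $F$ is a general fiber, and this is nonzero if $L$ is sufficiently ample.

If $\dim X \leq 4$ and (1) holds, then the fibers in Theorem~\ref{thm:main} are acyclic by Hodge symmetry. It remains to compactify $X^0 \to Y^0$ to a morphism of smooth projective varieties.
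\end{proof}

\begin{remark}
The fibers $F$ in Theorem~\ref{thm:main} have trivial normal bundles and no forms of degree one or two. The conormal filtrations on $\Omega^1_X|_F$ and $\Omega^2_X|_F$ then show that $T_F$ lies in the kernel of every holomorphic one-form and two-form on $X$. So the conditions of Corollary~\ref{cor:classification} are equivalent in any dimension, provided that the common kernel of these forms at a general point has dimension at most four. They are also equivalent for a fivefold with a nonzero holomorphic form of degree $1$, $2$, $4$ or $5$, since then $d < 5$.
\end{remark}

We finish with a variety for which neither canonical sections nor $\Pic^0$ give any information.

\begin{example}
Let $S_1$ be a projective K3 surface with a symplectic involution and let $S_2$ be the K3 cover of an Enriques surface. The diagonal involution on $S_1 \times S_2$ is free; let $X$ be the quotient. Up to scaling, the only holomorphic form of positive degree on $X$ is the two-form $\sigma$ coming from $S_1$. In particular, $\Pic^0(X) = 0$ and $|K_X| = \varnothing$. A general leaf of the kernel of $\sigma$ is a copy of $S_2$. By the remark above a general fiber in Theorem~\ref{thm:main} would be either this K3 surface or a rational curve. The first has a two-form, and the second is impossible since $X$ is not uniruled. Hence $X$, although it maps onto an Enriques surface, has no decomposition of fiber type. The same argument applies to all smooth projective birational models of $X$.
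\end{example}

\begin{thebibliography}{BSW23}

\bibitem[BOR20]{BOR} P.~Belmans, S.~Okawa, A.~T.~Ricolfi, \textit{Moduli spaces of semiorthogonal decompositions in families}, arXiv:2002.03303.

\bibitem[BSW23]{BSW} J.-M.~Bismut, S.~Shen, Z.~Wei, \textit{Coherent sheaves, superconnections, and Riemann--Roch--Grothendieck}, Progr. Math. 347, Birkh\"auser, 2023; arXiv:2102.08129.

\bibitem[Blo10]{Blo} J.~Block, \textit{Duality and equivalence of module categories in noncommutative geometry}, in: A celebration of the mathematical legacy of Raoul Bott, CRM Proc. Lecture Notes 50, Amer. Math. Soc., 2010; arXiv:math/0509284.

\bibitem[Cam81]{Cam} F.~Campana, \textit{Cor\'eduction alg\'ebrique d'un espace analytique faiblement k\"ahl\'erien compact}, Invent. Math. 63 (1981), 187--223.

\bibitem[Cau21]{Cau} F.~Caucci, \textit{Paracanonical base locus, Albanese morphism, and semi-orthogonal indecomposability of derived categories}, arXiv:2110.06795.

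\bibitem[Del74]{Del} P.~Deligne, \textit{Th\'eorie de Hodge, III}, Publ. Math. IH\'ES 44 (1974), 5--77.

\bibitem[HMS08]{HMS} D.~Huybrechts, E.~Macr\`i, P.~Stellari, \textit{Stability conditions for generic K3 categories}, Compos. Math. 144 (2008), 134--162.

\bibitem[KO15]{KO} K.~Kawatani, S.~Okawa, \textit{Nonexistence of semiorthogonal decompositions and sections of the canonical bundle}, arXiv:1508.00682.

\bibitem[Kol86]{Kol86} J.~Koll\'ar, \textit{Higher direct images of dualizing sheaves I}, Ann. of Math. 123 (1986), 11--42.

\bibitem[Kol96]{Kol96} J.~Koll\'ar, \textit{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kuz09]{Kuz09} A.~Kuznetsov, \textit{Hochschild homology and semiorthogonal decompositions}, arXiv:0904.4330.

\bibitem[Kuz11]{Kuz11} A.~Kuznetsov, \textit{Base change for semiorthogonal decompositions}, Compos. Math. 147 (2011), 852--876.

\bibitem[Lin21]{Lin} X.~Lin, \textit{On nonexistence of semi-orthogonal decompositions in algebraic geometry}, arXiv:2107.09564.

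\bibitem[Oka23]{Oka} S.~Okawa, \textit{Semiorthogonal indecomposability of minimal irregular surfaces}, arXiv:2304.14048.

\bibitem[Pir23]{Pir23} D.~Pirozhkov, \textit{Stably semiorthogonally indecomposable varieties}, \'Epijournal G\'eom. Alg\'ebrique 7 (2023).

\bibitem[Pir25]{Pir25} D.~Pirozhkov, \textit{Admissible subcategories supported on curves}, arXiv:2506.16567.

\bibitem[Pir26]{Pir26} D.~Pirozhkov, \textit{On the support of admissible subcategories}, arXiv:2605.28624.

\bibitem[Tod09]{Tod} Y.~Toda, \textit{Deformations and Fourier--Mukai transforms}, J. Differential Geom. 81 (2009), 197--224.

\end{thebibliography}
\end{document}
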